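\documentclass{article}
\usepackage{amsmath,amssymb}
\newenvironment{proof}{\par\medskip\noindent{\em Proof:} }{\hfill$\Box$\par\medskip}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\Lie}{\mathfrak{g}}
\newcommand{\alc}{\mathfrak{A}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\numberwithin{equation}{section}
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}

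\begin{document}

\begin{center}
{\Large Stationary phase for Chern--Simons theory\\ with any simple gauge group and Wilson lines}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
This paper proves that the Witten--Reshetikhin--Turaev invariants have the large-level expansion which stationary phase predicts for the Chern--Simons path integral. The gauge group is any compact, simply connected, simple Lie group. The manifold is any closed oriented three-manifold, and it may contain Wilson lines whose colors are fixed or proportional to the level. Up to an error smaller than every power of the level, the invariant is a finite sum of finite-dimensional oscillatory integrals with analytic phases, whose critical values are Chern--Simons invariants of flat connections. The asymptotic expansion conjecture follows in every rank, for manifolds and for links, provided logarithms are admitted at degenerate flat connections. Nondegenerate components contribute no logarithms, and for fixed colors their leading coefficient is Witten's torsion integral times an eighth root of unity.
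\end{abstract}

\section*{Introduction}

The aim of this paper is to justify the stationary phase approximation for Chern--Simons gauge theory. Fine and Sawin \cite{FS16} construct the path integral of supersymmetric quantum mechanics and show that steepest descent computes its asymptotics, which turns a heuristic argument for the index theorem into a proof. They end by proposing to establish the semiclassical approximation in field theories whose path integrals have mathematical consequences. Chern--Simons theory poses this problem in a particularly definite form. Reshetikhin and Turaev \cite{RT91} gave its path integral a rigorous value by means of quantum groups. Witten's stationary phase argument \cite{Wit89} predicts that flat connections, which play no part in that definition, govern the value at large level. Freed and Gompf \cite{FG91} and Jeffrey \cite{Jef92} refined the predicted leading term. Andersen \cite{And13} formulated the asymptotic expansion conjecture for general gauge group, and Andersen, Himpel, J{\o}rgensen, Martens and McLellan \cite{AHJ17} extended it to links whose colors grow with the level.

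Published proofs treat special families of manifolds. For $SU(2)$ these include lens spaces and torus bundles \cite{Jef92}, many Dehn fillings of the figure eight knot \cite{CM15}, and Seifert homology spheres \cite{AHL25}; see \cite{Mur25} for plumbed manifolds. In higher rank there are results for lens spaces \cite{HT02} and, using the gauge-theoretic form of the invariants, for various mapping tori \cite{And13,AHJ17,Cha16,AP19}. The theorem below places no restriction on the manifold, the link or the Lie type. The holonomy around a Wilson line may lie in any rational conjugacy class, regular or not.

The closest earlier argument is that of Charles and March\'e \cite{CM15}. They show that the vector of the figure eight knot is a Lagrangian state by solving equations it satisfies, and they fix the constant of integration from a known filling. This paper applies the same plan to handlebodies, in the half-density picture of Jeffrey and Weitsman \cite{JW93}. For $SU(2)$, the semiclassical behavior of curve operators is studied in \cite{MN08,MP15,Det14}. The device used here to avoid reducible connections, a connected sum with a fixed manifold, is modeled on framed instanton homology \cite{KM11}.

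\subsection*{Technical Introduction}

Let $G$ be the gauge group, $k$ the level, $h^\vee$ the dual Coxeter number and $r=k+h^\vee$. Let $M$ contain a framed oriented link $J$ whose $j$th component has color $k\theta_j$, and a ribbon graph $K$ with fixed colors. Heuristically the invariant is
\[
Z_r(M,J,K)=\int e^{2\pi ik\cs(A)}\,W_J(A)\,W_K(A)\,\mathcal{D}A ,
\]
where the $W$'s are Wilson observables. The factor $W_K$ is part of the amplitude, while $W_J$ oscillates as fast as the exponential. The stationary points are the flat connections on $M\setminus J$ whose $j$th meridional holonomy is conjugate to $e^{2\pi i\theta_j}$. Thm.~\ref{th:main} proves that
\[
Z_r(M,J,K)\sim\sum_N e^{2\pi ir\cs(N)}\sum_{a,b}z_{N,a,b}\,r^a(\log r)^b ,
\]
where $N$ runs over the components of the space of these connections. It also bounds the exponents by twisted cohomology. Thm.~\ref{th:lead} computes the leading coefficient of a nondegenerate component when $J$ is empty.

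A Heegaard splitting writes $Z_r$ as the inner product of two vectors in the Hilbert space of a surface. Sect.~\ref{sc:states} finds enough operators annihilating each vector to cut out a Lagrangian in the moduli space of the surface. For a color $k\theta$ this rests on a count of fusion multiplicities in terms of the centralizer of $e^{2\pi i\theta}$. Sect.~\ref{sc:calc} builds a pseudodifferential calculus directly from the Wilson operators, and shows that it is locally the usual one on $L^2(\RR^n)$. This needs neither a basis of the Hilbert space nor a comparison with geometric quantization. Sect.~\ref{sc:lag} solves the equations in these local models. Two extra handles, carrying a cutoff, keep the calculation in the smooth part of the moduli space. Sect.~\ref{sc:asym} applies finite-dimensional stationary phase.

\section{Observables and states}\label{sc:states}

\subsection{The invariants}

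Let $G$ be compact, simple and simply connected, with Lie algebra $\Lie$, dimension $d$, Weyl vector $\varrho$ and highest root $\alpha_0$. Normalize the invariant form on $\Lie_\CC$ by $(\alpha_0,\alpha_0)=2$. Give $\Lie$ the inner product $\ip{\cdot,\cdot}=-(\cdot,\cdot)/4\pi^2$, and use it for all volumes. Let $\alc$ be the closed alcove of dominant $\theta$ with $(\theta,\alpha_0)\le1$. Write $C_\theta$ for the conjugacy class of $e^{2\pi i\theta}$ and $G_\theta$ for its centralizer. The group $G_\theta$ is connected. Its simple roots are the simple roots orthogonal to $\theta$, together with $-\alpha_0$ if $(\theta,\alpha_0)=1$. Put
\[
\hbar=\frac1{2\pi r},\qquad \nu=i\hbar .
\]

Let $\Cat_r$ be the modular category of the quantum group of $\Lie$ at $\mathsf q=e^{\pi i/\ell r}$, where $\ell\in\{1,2,3\}$ is the lacing number \cite{AP95,BK01,Saw06}. Its simple objects $V_\lambda$ are indexed by the weights in $k\alc$. Write $Z_r$ for the Reshetikhin--Turaev invariant of closed oriented three-manifolds containing colored ribbon graphs \cite{Tur94}, normalized by $Z_r(S^1\times S^2)=1$. The invariant of an unknot of color $\lambda$ in $S^3$ is
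\[
\eta_\lambda=c_G\, r^{-\operatorname{rank}G/2}\prod_{\alpha>0}2\sin\frac{\pi(\lambda+\varrho,\alpha)}r ,
\]
where $c_G>0$ is such that $\eta=\eta_0$ is asymptotic to $r^{-d/2}/\Vol G$. With or without graphs,
\begin{equation}\label{eq:sum}
Z_r(M\#M')=Z_r(M)Z_r(M')/\eta .
\end{equation}
The gluing rules of the associated field theory hold up to a power of $\kappa=e^{\pi ikd/4r}$, with an exponent independent of $r$ and of the graphs.

Most objects below are sequences indexed by large $r$, and the index is usually suppressed. A sequence is \emph{tempered} if its norm grows at most polynomially, and \emph{negligible} if its norm is $O(\hbar^m)$ for all $m$. Write $\equiv$ for equality up to a negligible sequence.

\begin{definition}
A sequence of numbers is \emph{classical of order $a$} if it has an asymptotic expansion $r^a\sum_{l\ge0}c_l\nu^l$ with $c_0\neq0$. It is \emph{of real type} if in addition all the $c_l$ are real multiples of one eighth root of unity.
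\end{definition}

Each class is a group under multiplication and is closed under complex conjugation. Both $\kappa$ and $\eta$ are of real type, and $\eta_{k\theta}$ is classical of order $-\dim G_\theta/2$.

\subsection{The phase space}

Let $\Sigma_0$ be a closed oriented surface of genus $g\ge2$. Let $F$ bound a fixed handlebody $H_F$ of genus two, and set
\[
\Sigma=\Sigma_0\#F,\qquad n=(g+1)d .
\]
Let $\HH$ be the space which the field theory assigns to $\Sigma$. Call a homomorphism to $G$ \emph{good} if its centralizer is the center of $G$. Let $X$ be the space of conjugacy classes of good homomorphisms $\pi_1\Sigma\to G$. The argument uses three standard facts.

First, $X$ is a real analytic manifold of dimension $2n$ with the symplectic form $\omega=\int_\Sigma\ip{\cdot\wedge\cdot}$ \cite{AB83,Gol84}, and it is connected and simply connected. For the last assertion, $X$ is the quotient of the space of regularly stable holomorphic structures on the trivial bundle by a free action of the complex gauge group modulo its center \cite{Ram75}. This group is connected, and the space is the complement of a set of complex codimension at least two in an affine space \cite{AB83}, \cite[Thm.~II.6]{Fal93}.

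Second, with $\Vol X=\int_X|\omega^n|/n!$,
\begin{equation}\label{eq:vol}
\dim\HH=r^n\bigl(\Vol X+o(1)\bigr).
\end{equation}
Indeed $\dim\HH=\sum_\lambda\eta_\lambda^{-2g-2}$ by the Verlinde formula. After division by $r^n$ this tends to $|\mathrm{center}|\,(\Vol G)^{2g+2}\sum_\lambda(\dim V_\lambda)^{-2g-2}$, which is Witten's formula for the volume \cite{Wit91,AMW02}.

Third, $X$ carries the Chern--Simons line bundle $\LL$, with a unitary connection of curvature $-2\pi i\omega$. A flat connection on a compact oriented three-manifold determines a unit vector in the Chern--Simons line of its boundary. These vectors are parallel in families and multiply under gluing, and for a closed manifold the vector is the number $e^{2\pi i\cs}$ \cite{RSW89,Fre95}. The common sign of $\omega$ and $\cs$ is an orientation convention, which Lemma~\ref{lm:skein}(c) will fix.

Let $\Sigma^\circ$ be $\Sigma$ with a disc removed. Let $\OO$ be the algebra of invariant regular functions on $\Hom(\pi_1\Sigma^\circ,G_\CC)\cong G_\CC^{2g+4}$. Call a function \emph{real} if it is real on $G^{2g+4}$. Let $I\subset\OO$ be the invariant part of the ideal generated by the equations which make the boundary holonomy trivial. Choose real generators $x=(x_1,\dots,x_\Lambda)$ of $\OO$. Arrange that the first few, $t=(x_1,\dots,x_{\Lambda_0})$, generate the invariant functions of the holonomies along two loops in $F$ which freely generate $\pi_1H_F$. Let $Y\subset\RR^\Lambda$ be the set of real points of $\operatorname{Spec}\OO/I$.

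A good unitary homomorphism has a closed $G_\CC$-orbit, and its stabilizer in $G_\CC$ is the center. Near such an orbit the quotient map is a principal bundle, and $\operatorname{Spec}\OO/I$ is smooth of dimension $2n$ \cite{Gol84}. So $X$ is open in $Y$, and the differentials of the equations of $Y$ span the conormal bundle of $X$. Likewise the good part of $G^2/G$ is open in the real points of $G_\CC^2/\!/G_\CC$. Fix a small ball $\Delta$ in that good part, with an analytic section $\Delta\to G^2$, and put $\Omega=Y\cap t^{-1}(\Delta)$.

\begin{lemma}\label{lm:omega}
The open subset $\Omega$ of $Y$ is contained in $X$.
\end{lemma}

\begin{proof}
Every complex homomorphism over a point of $\Omega$ restricts on the two loops to a conjugate of a good unitary pair. All of them therefore have finite stabilizer, and so they form a single orbit. Choose $\rho$ in this orbit whose restriction is that pair. As the point is real, the image of $\rho$ under the conjugation of $G_\CC$ fixing $G$ is $\gamma\rho\gamma^{-1}$ for some $\gamma$. This $\gamma$ centralizes the pair, so it is central. Hence $\rho$ is unitary, and it is good.
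\end{proof}

\subsection{Graph operators}

Let $\CC\{\nu\}$ be the ring of convergent power series, and put $\mathsf q=e^{2\pi^2\nu/\ell}$. Let $\Cat$ be the ribbon category of weight modules for the quantum group which are free of finite rank over this ring. Each is a direct sum of modules $V_\lambda$, the morphism spaces are free, and reduction modulo $\nu$ gives the representation category of $G$. Any finitely many objects and morphisms specialize to $\Cat_r$ for all large $r$. A \emph{light graph} is a ribbon graph colored by $\Cat$. Links with fixed colors are examples.

The category has two commuting symmetries. The first is the adjoint. By the theorems of Kirillov and Wenzl \cite{Kir96,Wen98}, $\Cat_r$ is a unitary modular category. Its adjoints come from the invariant Hermitian forms on the $V_\lambda$, and from product forms corrected by the unitarized $R$-matrix. These forms are analytic in $\nu$ and reduce to the usual inner products. So the adjoint of a morphism of $\Cat$ is again a morphism of $\Cat$, with $\nu^*=-\nu$. The field theory is unitary \cite[Ch.~IV]{Tur94}; in particular $\HH$ is a Hilbert space.

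The second symmetry, written with a bar, conjugates the coefficients of power series, keeps $\nu$ fixed, and twists modules by the diagram automorphism $-w_0$. It preserves the coproduct, the $R$-matrix, the twist and the Hermitian forms, since these have real coefficients and are invariant under diagram automorphisms. Modulo $\nu$ it comes from an antilinear involution of $\Lie_\CC$ which differs from the compact conjugation by an inner automorphism.

Let $\Sk$ be the skein algebra of $\Sigma^\circ$: the $\CC\{\nu\}$-span of the light graphs in $\Sigma^\circ\times[0,1]$, modulo the relations of $\Cat$ in balls, with stacking as product. An element $K$ gives an operator $T_K$ on $\HH$. It also gives a function $f_K\in\OO$, by setting $\nu=0$ and contracting holonomies with coupons. Call $K$ \emph{real} if $\bar K=K$. Let $K^*$ be the reflected graph with adjoint coupons. Both $f_{\bar K}$ and $f_{K^*}$ equal $\overline{f_K}$ on $G^{2g+4}$.

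\begin{lemma}\label{lm:skein}
\begin{itemize}
\item[(a)] The map $K\mapsto f_K$ induces an isomorphism $\Sk/\nu\Sk\cong\OO$.
\item[(b)] $T_K^*=T_{K^*}$, and $\|T_K\|$ is bounded as $r\to\infty$.
\item[(c)] $[K,K']=-\nu K''$, where $f_{K''}=\{f_K,f_{K'}\}$ on $X$.
\item[(d)] Each real $f\in I$ equals $f_K$ for a real $K$ with $T_K=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Modulo $\nu$ the braiding is symmetric. A graph then retracts to a bouquet of circles, and is a combination of graphs with a single coupon and a simple color on each circle. By the Peter--Weyl theorem these map to a basis of $\OO$ as the coupons run over bases. This proves (a). In the same way, graphs with a free end of color $W$ realize all equivariant regular maps to $W$.

The first part of (b) is unitarity of the field theory. For the second, cut $\Sigma\times[0,1]$ into finitely many slices, each containing either a braid or one coupon; count cups and caps as coupons. A braid acts unitarily on the space of a surface with marked points. A coupon $\phi$ acts through a $*$-functor, so with norm at most $\|\phi\|$. The square of this is the spectral radius of $\phi^*\phi$, a matrix of fixed size whose entries are analytic in $\nu$.

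The square of the braiding is $1\pm\nu\sum_ae_a\otimes e_a+O(\nu^2)$, where $e_a$ is an orthonormal basis for $\ip{\cdot,\cdot}$. So passing $K$ through $K'$ gives $\pm\nu$ times the signed sum, over crossings, of insertions of this tensor. That sum is the Poisson bracket \cite{AMR96}. Fix the universal sign of $\omega$ so that (c) holds, with $\{p,q\}=1$ when $\omega=dp\wedge dq$.

For (d), let $\mu$ be the boundary holonomy in a faithful representation $V$. As $G_\CC$ is reductive, $I$ is spanned by the functions $\operatorname{tr}(F'(\mu-1))$, with $F'$ an equivariant regular map to $\End V$. Such a function comes from the difference of two graphs which are related by sliding a strand over the missing disc. So $f=f_K$ for a $K$ which vanishes in the skein algebra of $\Sigma$. The bar preserves this property, and $(K+\bar K)/2$ is the required element.
\end{proof}

By averaging, choose real $K_j$ with $f_{K_j}=x_j$ such that $T_j=T_{K_j}$ is self-adjoint. For $j\le\Lambda_0$ choose $K_j$ to lie over the part of $\Sigma$ coming from $F$.

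\subsection{Handlebodies and their annihilators}

From now on the points $\theta_j\in\alc$ are fixed, $k_0\ge1$ is an integer such that each $k_0\theta_j$ is a weight, and $k$ runs over the multiples of $k_0$. If all $\theta_j$ vanish, take $k_0=1$.

\begin{definition}
A \emph{decorated handlebody} $H$ is a boundary connected sum of $g+2$ solid tori with boundary $\Sigma$. The first $g$ fill $\Sigma_0$, and their framed oriented cores have colors $k\theta_j$. The last two form $H_F$, and for them $\theta_j=0$. Call $H$ \emph{plain} if all $\theta_j=0$.
\end{definition}

Let $v_H\in\HH$ be the vector of $H$. Its norm does not depend on $H$, by Eq.~\eqref{eq:sum} and the orthonormality of the colored solid tori. Let $\mu_j,\lambda_j$ be the meridians and framing longitudes, taken as standard generators of $\pi_1\Sigma^\circ$. Orient meridians so that a loop of color $V$ around a strand of color $\lambda$ acts by the scalar
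\begin{equation}\label{eq:loop}
\operatorname{tr}_V e^{2\pi i(\lambda+\varrho)/r}.
\end{equation}
Consider the equations
\begin{equation}\label{eq:lag}
\rho(\mu_j)\in (C_{\theta_j})_\CC,\qquad [\rho(\mu_j),\rho(\lambda_j)]=1\qquad(1\le j\le g+2).
\end{equation}
For each $j$ they define a bundle over a closed conjugacy class whose fiber is the centralizer. This is a smooth scheme of dimension $d$. Let $I_H\subset\OO$ be the invariant part of the ideal of Eq.~\eqref{eq:lag}, and let $L_H$ be its zero set in $X$. Then $L_H$ is an analytic submanifold of dimension $n$, and the differentials of the real elements of $I_H$ span its conormal bundle. The set $L_H\cap\Omega$ is the product of $\Delta$ with a compact connected manifold, which is $G^g$ if $H$ is plain.

Assign a Chern--Simons vector to a solid torus with core colored $k\theta$ as follows. Given a flat connection on its boundary with meridional holonomy in $C_\theta$, deform the longitudinal holonomy to $1$ within the centralizer of the meridional one. Take the vector of the solid torus in which the longitude bounds, and parallel transport it back. Over this set of boundary values the line bundle is flat, with holonomies $e^{2\pi i(\theta,\gamma)}$ for $\gamma$ in the coroot lattice. So the vector is defined up to a $k_0$th root of unity. For $\theta=0$ it is the usual vector of the solid torus.

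Gluing these vectors to that of the exterior of the cores gives a parallel unit section $s_H$ of $\LL$ over $L_H$, defined up to a $k_0$th root of unity. In particular $L_H$ is Lagrangian. If $H$ is plain, $s_H$ is single-valued. The same gluing defines $\cs(\rho)\in\RR/k_0^{-1}\ZZ$ for a flat connection on the exterior of a framed link in a closed manifold, when its meridional holonomies lie in the $C_{\theta_j}$. This function is locally constant.

The following lemma allows $\theta$ to lie on any face of the alcove.

\begin{lemma}\label{lm:fusion}
For a fixed object $W$ of $\Cat$ and large $k$,
\[
\dim\Hom_{\Cat_r}(V_{k\theta},W\otimes V_{k\theta})=\dim W^{G_\theta}.
\]
\end{lemma}

\begin{proof}
Let $m_W$ denote weight multiplicity. The quantum Racah formula \cite{AP95,Saw06} gives the left side as
\[
\sum_w(-1)^w\,m_W\bigl(w(k\theta+\varrho)-(k\theta+\varrho)\bigr),
\]
summed over the group generated by the reflections in the walls of $r\alc$. Write $k\theta+\varrho=r\theta+\delta$, where $\delta=\varrho-h^\vee\theta$. If $w$ moves $r\theta$, it moves it by at least a fixed multiple of $r$, and the term vanishes for large $r$. The linear parts $\dot w$ of the remaining $w$ form the Weyl group of $G_\theta$, and their terms are $(-1)^wm_W(\dot w\delta-\delta)$.

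Now $\delta$ takes the value $1$ on each simple coroot of $G_\theta$. This is clear for those orthogonal to $\theta$, and for $-\alpha_0$ the value is $-(h^\vee-1)+h^\vee$. So $\delta$ may be replaced in $\dot w\delta-\delta$ by the Weyl vector of $G_\theta$. By the Weyl character formula the sum is then the multiplicity of the trivial representation of $G_\theta$ in $W$.
\end{proof}

\begin{proposition}\label{pr:ann}
Each $f\in I_H$ equals $f_K$ for some $K\in\Sk$ with $T_Kv_H=0$. If $H$ is plain and $f$ is real, $K$ can be chosen real.
\end{proposition}

\begin{proof}
By reductivity, $I_H$ is spanned by contractions of an equivariant regular map $F$ to a module $W$ with an arbitrary equivariant regular map to $W^*$, where $F$ is of one of two kinds. Either $F=[\rho(\mu_j),\rho(\lambda_j)]-1$ in a faithful representation, or $F$ is a function of $\rho(\mu_j)$ vanishing on $C_{\theta_j}$. Represent the contraction by two graphs joined by a strand of color $W$, and push the graph of $F$ into $H$. For the first kind, the commutator bounds a disc which misses the cores, so the two terms can be represented by isotopic graphs.

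For the second kind write $\theta=\theta_j$ and $\gamma=e^{2\pi i\theta}$. A graph representing an equivariant map $F\colon G_\CC\to W$ winds around a short segment of the core. Together they give a morphism $\widehat F\colon V_{k\theta}\to W\otimes V_{k\theta}$. Similarly an equivariant $F'\colon G_\CC\to W^*$ gives a morphism $\widehat F'$ in the other direction. The composite is the action of a closed light graph in a solid torus linking the core. That graph is a $\CC\{\nu\}$-combination of simple loops. Since $(k\theta+\varrho)/r=\theta+\delta/r$, Eq.~\eqref{eq:loop} shows that the scalar $\widehat F'\widehat F$ is a convergent series in $\nu$ with constant term $F'(\gamma)\cdot F(\gamma)$.

The class of $\gamma$ is closed, so each vector in $W^{G_\theta}$ is the value at $\gamma$ of an equivariant regular map. Choose $F_1,\dots,F_e$ whose values form a basis, and $F'_1,\dots,F'_e$ whose values form the dual basis. The matrix $\widehat F'_a\widehat F_b$ is $1+O(\nu)$, so the $\widehat F_b$ are independent. By Lemma~\ref{lm:fusion} they are a basis of the morphism space. Expand $\widehat F$ in this basis by pairing with the $\widehat F'_a$. As $F(\gamma)=0$,
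\[
\widehat F=\nu\sum_bc_b(\nu)\widehat F_b,\qquad c_b\in\CC\{\nu\}.
\]
Subtracting the right side from the graph of $F$ leaves $f_K$ unchanged and makes $T_Kv_H=0$.

If $H$ is plain, the graph of $F$ lies in a ball, and its value in $\Cat$ is divisible by $\nu$. Subtract that value instead. Then $K$ vanishes in the skein module of $H$, and it can be averaged with $\bar K$.
\end{proof}

\begin{lemma}\label{lm:haar}
If $H$ is plain, $\ip{T_Kv_H,v_H}/\|v_H\|^2$ tends to the Haar average of $f_K$ over $\Hom(\pi_1H,G)=G^{g+2}$.
\end{lemma}

\begin{proof}
In $H$, write $K$ as a $\CC\{\nu\}$-combination of graphs which meet each meridian disc in one simple color. If a color is nontrivial, the graph meets a sphere in the double of $H$ in that color alone, so its invariant is zero. Its Haar average is zero by Schur orthogonality. If all colors are trivial, the graph is a multiple of the empty one.
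\end{proof}

\section{A symbol calculus}\label{sc:calc}

\subsection{Smooth functions of graph operators}

For a tuple $Q$ of bounded self-adjoint operators and $a(z)=\int\hat a(\xi)e^{i\xi\cdot z}d\xi$, the Weyl calculus \cite{And69} sets $a(Q)=\int\hat a(\xi)e^{i\xi\cdot Q}d\xi$. Take $Q=T=(T_1,\dots,T_\Lambda)$. By Lemma~\ref{lm:skein}(b) and the Paley--Wiener theorem, $f\mapsto f(T)$ is a distribution supported in a ball independent of $r$. So $f(T)$ is defined for all smooth $f$, and its norm is bounded, uniformly in $r$, by a multiple of the $C^{\Lambda+1}$ norm of $f$ on a larger ball. Polynomials give symmetrized products, and $f(T)^*=\bar f(T)$.

In the next lemma, $\sim$ means that the remainder after $m$ terms is bounded by $\hbar^m$ times finitely many derivatives of $f$.

\begin{lemma}\label{lm:exp}
\begin{itemize}
\item[(a)] If $K\in\Sk$ and $h$ is a polynomial with $h(x)=f_K$, there are differential operators $D_l$, with $D_0$ multiplication by $h$, such that
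\begin{equation}\label{eq:exp}
T_Kf(T)\sim\sum_l\nu^l(D_lf)(T).
\end{equation}
\item[(b)] Suppose each member $Q_j$ of a self-adjoint tuple has an expansion of this form, with $D_0$ a real function $z_j$. Then for $a\in C_c^\infty$ so does $a(Q)$. Its $D_0$ is $a(z)$, and each of its $D_l$ is a finite sum $\sum_\alpha(\partial^\alpha a)(z)D_{l,\alpha}$.
\end{itemize}
If the data are real, the resulting differential operators have real coefficients.
\end{lemma}

\begin{proof}
For (a), use induction on the order $m$ of the remainder. Expand the conjugation in
\[
\partial_{\xi_j}e^{i\xi\cdot T}=i\int_0^1e^{is\xi\cdot T}\,T_j\,e^{-is\xi\cdot T}\,ds\;e^{i\xi\cdot T}
\]
by Taylor's formula. An $l$-fold commutator in $\Sk$ is divisible by $\nu^l$. So integration against $\hat f$ gives
\[
(x_jf)(T)=T_jf(T)+\sum_{1\le|\alpha|<m}\nu^{|\alpha|}\,T_{K_{j,\alpha}}(\partial^\alpha f)(T)+O(\hbar^m),
\]
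with $K_{j,\alpha}$ real. The inductive hypothesis expands the sum to order $m$. This proves the claim to order $m$ for the $K_j$, and hence for their products. Finally $K=h(K_1,\dots,K_\Lambda)+\nu K'$ by Lemma~\ref{lm:skein}(a), where $K'$ can be taken real if $K$ and $h$ are. The inductive hypothesis covers $K'$.

For (b), let $D_{j,l}$ be the operators of $Q_j$. Solve
\[
\partial_sf_s=\sum_{j,l}i\xi_j\,\nu^lD_{j,l}f_s,\qquad f_0=f,
\]
in formal powers of $\nu$. Each coefficient is $e^{is\xi\cdot z}$ times a differential operator, polynomial in $s$ and $i\xi$, applied to $f$. By Duhamel's formula and the unitarity of $e^{is\xi\cdot Q}$, the first $m$ terms of $f_1(T)$ equal $e^{i\xi\cdot Q}f(T)$ up to $\hbar^m$ times a polynomial in $|\xi|$. Integrate against $\hat a(\xi)$.
\end{proof}

\begin{definition}
Let $\Psi$ consist of the sequences of operators on $\HH$ which have an asymptotic expansion $P\sim\sum_l\nu^lf_l(T)$ in norm, with $f_l\in C^\infty(\RR^\Lambda)$. Call $P$ \emph{real} if the $f_l$ can be chosen real. Its \emph{symbol} is $\sigma(P)=f_0|_X$. The \emph{microsupport} $\WF(u)$ of a tempered vector or operator $u$ is the complement of the set of $y\in\RR^\Lambda$ for which $\psi(T)u\equiv0$ for some $\psi$ with $\psi(y)\ne0$. An equation holds \emph{microlocally} on a set which misses the microsupport of its error.
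\end{definition}

By Lemma~\ref{lm:exp}, $\Psi$ contains the $T_K$ and is a $*$-algebra. Its product is given by bidifferential operators, beginning with the pointwise product. Real elements form a real subalgebra. Formal series can be summed in $\Psi$ by truncating at an order which grows slowly with $r$.

The usual formal arguments therefore apply. An operator has a microlocal inverse wherever $f_0\neq0$, and a partition of unity $\psi_i$ gives operators $\psi_i(T)$ with sum $1$. It follows that $\WF(Pu)\subset\WF(P)\cap\WF(u)$, that a sequence with empty microsupport is negligible, and that vectors with disjoint microsupports have negligible inner product.

\begin{proposition}\label{pr:symbol}
\begin{itemize}
\item[(a)] Every microsupport is a compact subset of $Y$. If $f_0$ vanishes on an open $U\subset X$, then $P=\nu P'$ microlocally near any given compact subset of $U$, with $P'\in\Psi$ real if $P$ is.
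\item[(b)] If $f_0|_X$ is not identically zero, then $\liminf\|P\|>0$. In particular $\sigma$ is well defined.
\item[(c)] $\sigma(\frac i\hbar[P,P'])=\{\sigma(P),\sigma(P')\}$.
\end{itemize}
\end{proposition}

\begin{proof}
If $h$ is a real polynomial with $h(x)\in I$, then Lemma~\ref{lm:skein}(d) and Eq.~\eqref{eq:exp} give
\[
(hf)(T)\sim-\sum_{l\ge1}\nu^l(D_lf)(T).
\]
A function supported away from $Y$ is a sum of such products $hf$ with no larger support. Iterating shows that it gives a negligible operator. By Hadamard's lemma, a function which vanishes on $X$ and is supported near a compact subset of $X$ is also such a sum. This proves (a).

Two applications of $[e^{i\xi\cdot T},B]=\int_0^1e^{is\xi\cdot T}[i\xi\cdot T,B]e^{i(1-s)\xi\cdot T}ds$ give
\[
[f(T),f'(T)]=\sum_{j,l}[T_j,T_l]\,(\partial_jf\,\partial_lf')(T)+O(\hbar^2).
\]
By Lemma~\ref{lm:skein}(c), then, $\frac i\hbar[f(T),f'(T)]=f''(T)+O(\hbar)$, where $f''$ extends $\{f,f'\}$ and is supported where $f$ is. So (c) will follow from (b).

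Lemma~\ref{lm:haar} extends from polynomials to smooth functions by density. Applied to $P^*P$, it proves (b) when $f_0$ is nonzero somewhere on $L_H$ for a plain $H$. In general, multiply by a cutoff so that $f_0$ is supported near a point of $X$ where it is nonzero. Let $b$ be real and supported near a compact subset of $X$. Let $f_s$ be a smooth family of extensions, supported in the same way, of the pullbacks of $f_0|_X$ by the Hamiltonian flow of $b$. By the commutator formula and the proof of (a), the $s$-derivative of $e^{-isb(T)/\hbar}f_s(T)e^{isb(T)/\hbar}$ is $O(\hbar)$. Hence $\|f_s(T)\|=\|f_0(T)\|+O(\hbar)$. Compositions of such flows act transitively on the connected manifold $X$, which reduces (b) to the first case.
\end{proof}

\subsection{Local coordinates}

Write $a^w$ for the Weyl quantization on $L^2(\RR^n)$ of a symbol $a\sim\sum\nu^la_l$ \cite{Zwo12}, and call it real if the $a_l$ are real. The next proposition is a local form of the Stone--von Neumann theorem. It includes the statement that the multiplicity is one.

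\begin{proposition}\label{pr:chart}
Let $z=(q,p)$ be Darboux coordinates centered at a point of $X$. There are a coordinate ball $B$ and uniformly bounded maps $S\colon L^2(\RR^n)\to\HH$ with the following property. Modulo negligible operators, $P\mapsto S^*PS$ and $a^w\mapsto Sa^wS^*$ are inverse $*$-isomorphisms between the $P\in\Psi$ with $\WF(P)\subset B$ and the $a^w$ with $a$ compactly supported in $B$. They preserve leading symbols, microsupports and reality. Both $S^*S$ and $SS^*$ equal $1$ microlocally on $B$.
\end{proposition}

\begin{proof}
First construct real self-adjoint $Q_j\in\Psi$, with symbols $z_j$ near the center, such that
\begin{equation}\label{eq:ccr}
\tfrac i\hbar[Q_j,Q_l]=\{z_j,z_l\}
\end{equation}
microlocally on a ball. Begin with extensions of the $z_j$, evaluated at $T$. Suppose the error is $\nu^mE_{jl}$ with $E_{jl}$ real. The error is self-adjoint, so $\sigma(E_{jl})=0$ if $m$ is odd. If $m$ is even, the Jacobi identity says that the $\sigma(E_{jl})$ define a closed two-form. By the Poincar\'e lemma $\sigma(E_{jl})=\{z_j,b_l\}-\{z_l,b_j\}$ with $b_j$ real, and subtracting $\nu^mb_j(T)$ from $Q_j$ removes it. In either case Prop.~\ref{pr:symbol}(a) raises $m$, on a slightly smaller ball. Shrink by summable amounts and sum the corrections. Choose $\epsilon>0$ so that Eq.~\eqref{eq:ccr} holds on $B_{11}$, where $B_c$ is the ball of radius $c\epsilon$.

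For $w\in\RR^{2n}$ let $l_w$ be the linear Hamiltonian whose time-one flow is translation by $w$. Put $U(w)=e^{-il_w(Q)/\hbar}$, and let $U_0(w)$ be the corresponding operator on $L^2(\RR^n)$. Fix a real self-adjoint $C\in\Psi$ with $\WF(C)\subset B_4$ which equals $1$ microlocally on $B_3$. For $|w|\le6\epsilon$, solve $\partial_sC_s+\frac i\hbar[l_w(Q),C_s]\equiv0$ with $C_0=C$, order by order. Each step is a transport equation along the translation. Duhamel's formula then shows, uniformly in $w$, that $U(w)C$ has microsupport in $B_4+w$. So Eq.~\eqref{eq:ccr} may be used on its range. Differentiating along rays gives $U(w)^*QU(w)C\equiv(Q+w)C$, and from this
\begin{equation}\label{eq:weyl}
U(w)U(w')C\equiv c(w,w')\,U(w+w')C\qquad(|w|,|w'|\le3\epsilon),
\end{equation}
with the same scalar $c(w,w')$ as for $U_0$.

For an operator $A=\int\phi(w)U_0(w)\,dw$ with Schwartz kernel, put $U[A]=\int\phi(w)U(w)\,dw$. Then $U[A^*]=U[A]^*$ and $U[a^w]=a(Q)$. Let $V$ be the span of the Hermite functions $h_0,h_1,\dots$ of oscillator energy at most $\epsilon^2/2$. Its dimension is polynomial in $r$, and it is microlocalized in $\overline B_1$. So for $A$ in the unit ball of $\End V$, the function $\phi$ is tempered in $L^1$ and negligible outside $|w|\le3\epsilon$. The same holds for $A=a^w$ with $a\in C_c^\infty$. For all such operators Eq.~\eqref{eq:weyl} gives
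\[
U[A]\,U[A']\,C\equiv U[AA']\,C .
\]
Take $\psi\in C_c^\infty(B_2)$ equal to $1$ near $\overline B_1$. For $A\in\End V$ it follows that $U[A]C\equiv\psi(Q)U[A]C$. The microsupport of $U[A]C$ lies in $B_7$, and there that of $\psi(Q)$ lies in $B_2$, by Lemma~\ref{lm:exp}(b). Hence $U[A]C\equiv CU[A]C$. Consequently $\pi(A)=CU[A]C$ is a $*$-homomorphism on $\End V$ up to negligible errors.

Let $E_{ij}$ be the matrix units of $V$. Let $\EE$ be the spectral subspace of $\pi(E_{00})$ for the eigenvalues above $1/2$. Its projection differs negligibly from $\pi(E_{00})$. Define $S\colon L^2(\RR^n)\otimes\EE\to\HH$ by $S(h_i\otimes e)=\pi(E_{i0})e$, and by zero on $V^\perp\otimes\EE$. The relations among matrix units give
\[
S^*S\equiv1_V\otimes1,\qquad S(A\otimes1)S^*\equiv\pi(A).
\]
Let $B=B_{1/2}$. If $a$ is compactly supported in $B$, then $a^w\equiv1_Va^w1_V$, and so $S(a^w\otimes1)S^*\equiv Ca(Q)C$. By Lemma~\ref{lm:exp}(b) this is an element of $\Psi$ with symbol $a_0$, microsupported in the support of $a$, and real if $a$ is. Every $P$ with $\WF(P)\subset B$ arises in this way: subtract $C\sigma(P)(Q)C$, divide by $\nu$ using Prop.~\ref{pr:symbol}(a), and repeat. This procedure also preserves reality.

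It remains to show that $\dim\EE=1$ for large $r$. Prop.~\ref{pr:symbol}(b) gives $\dim\EE\ge1$. For $\WF(P)\subset B$, the trace formula for Weyl operators gives
\[
\operatorname{Tr}P=r^n\dim\EE\,\Bigl(\int_X\sigma(P)+O(\hbar)\Bigr).
\]
Fix $0\le\psi_1\le1$ whose support meets $Y$ in a compact subset of $B$, with $\int_X\psi_1>0$. Add finitely many $\psi_i\ge0$, each supported in the same way in a ball of the kind just constructed, so that $\psi=\sum\psi_i$ satisfies $\psi\le1$ and $\int_X\psi+\int_X\psi_1>\Vol X$. For each $c>1$ the function $c-\psi$ is a smooth square, so $\psi(T)\le1+o(1)$. By Eq.~\eqref{eq:vol}, $r^{-n}\operatorname{Tr}\psi(T)\le\Vol X+o(1)$. If $\dim\EE\ge2$, the left side is at least $\int_X\psi+\int_X\psi_1-o(1)$. So this happens for only finitely many $r$.
\end{proof}

\section{Lagrangian states}\label{sc:lag}

\subsection{Relating different charts}

Let $L\subset\RR^{2m}$ be a germ of a Lagrangian and $\varphi$ a primitive of $p\cdot dq$ on $L$. Suppose first that $L$ is a graph over $q$. A \emph{classical state} on $L$ with phase $\varphi$ is a sequence microlocally equal to
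\begin{equation}\label{eq:wkb}
c\,e^{i\varphi(q)/\hbar}\,a(q;\hbar),\qquad a\sim\sum_l\nu^la_l ,
\end{equation}
where $a_0$ is nowhere zero and $c$ is a classical sequence. Its order is that of $c$. It is a \emph{real state} if the $a_l$ are real and $c$ is of real type. For general $L$, impose these conditions after a unitary partial Fourier transform which makes $L$ a graph. Since $1/\hbar=2\pi r$, only $\varphi$ modulo $\ZZ$ matters.

Apart from its exponential factor, a nondegenerate stationary phase expansion consists of a power of $r$, an eighth root of unity, and a series in $\nu$ of real differential operators. So these definitions do not depend on the Fourier transform chosen. Call an operator a \emph{real Fourier integral operator} if its kernel is a real state on the graph of a canonical transformation. For the same reason, such operators are closed under composition and adjoints, and they preserve both classes of states. Phases add in the usual way \cite{Zwo12}.

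\begin{lemma}\label{lm:wkb}
Suppose $u\in L^2(\RR^m)$ is tempered and is annihilated, microlocally near a point of $L$, by $m$ Weyl operators whose leading symbols are real, vanish on $L$ and have independent differentials. Then near that point $u$ is a tempered scalar sequence times a classical state of order zero with phase $\varphi$. If the operators are real, the state can be taken real.
\end{lemma}

\begin{proof}
A partial Fourier transform and multiplication by $e^{-i\varphi/\hbar}$ reduce to $L=\{p=0\}$ near the origin. Both preserve real symbols. Left combinations of the given operators then have symbols $p_j+\nu b_j$. Write $b_j=b_j(q,0)+\sum c_{jl}p_l$, and subtract $\nu\sum c_{jl}^w(p_l+\nu b_l)^w$. Repeating this at each order yields annihilators $p_j^w+\nu\beta_j(q;\hbar)$, where $\beta_j$ has an expansion in $\nu$. It is real if the original operators were.

Cut $u$ off near the origin of phase space. Its microsupport then lies in $\{p=0\}$, so $\partial_ju=\beta_ju$ holds near $q=0$ with an error negligible in every $C^l$ norm. Integration along rays gives $u(q)\equiv u(0)\exp\int_0^1q\cdot\beta(sq;\hbar)\,ds$.
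\end{proof}

A \emph{chart} consists of $z$, $B$ and $S$ as in Prop.~\ref{pr:chart}, together with a unit frame $e$ of $\LL$ in which the connection is $d-2\pi i\,p\cdot dq$. A parallel unit section over a Lagrangian is $e^{2\pi i\varphi}e$ with $d\varphi=p\cdot dq$, so it determines a phase. Two frames satisfy $e=e^{2\pi i\phi}e'$ with $d\phi=p'\cdot dq'-p\cdot dq$, so $\phi$ is a phase on the graph of the change of coordinates.

\begin{proposition}\label{pr:atlas}
The maps $S$ of all charts can be multiplied by sequences of unit complex numbers so that every $S'^*S$ is, on the overlap, microlocally a real Fourier integral operator with phase $\phi$.
\end{proposition}

\begin{proof}
Near a point of the overlap, Prop.~\ref{pr:chart} gives real symbols $a_j$, with leading terms $z_j'$ expressed in the coordinates $z$, such that $(z'_j)^wS'^*S=S'^*Sa_j^w$ microlocally. These are $2n$ real equations for the kernel, and their leading symbols cut out the graph. By Lemma~\ref{lm:wkb}, $S'^*S=cA$ there, where $A$ is a real Fourier integral operator with phase $\phi$. Microlocal unitarity gives $|c|^{-2}=A^*A$. So $|c|$ is of real type, and it can be absorbed in $A$.

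Let $\Gamma$ be the group of unit sequences modulo those of real type, with the discrete topology. The class of $c$ in $\Gamma$ is uniquely determined and locally constant on the overlap. Composition shows that these classes form a \v Cech cocycle. They therefore define a principal $\Gamma$-bundle on $X$. As $X$ is simply connected this bundle is trivial, and a trivialization provides the required factors.
\end{proof}

Fix such factors. It now makes sense to call $u\in\HH$ a classical or real state on a Lagrangian in $X$, with phase a given parallel section of $\LL$: require this of $S^*u$ in any chart. The order is also well defined, since the transitions are microlocally unitary. Changing the section by a $k_0$th root of unity $\zeta$ multiplies Eq.~\eqref{eq:wkb} by the constant $\zeta^r=\zeta^{h^\vee}$, which does not affect being classical.

\begin{lemma}\label{lm:pair}
Let $u,u'$ be classical states of order zero on analytic Lagrangians $L,L'$, with phases $s,s'$. If $P\in\Psi$ is microsupported close enough to a point of $L\cap L'$, then
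\begin{equation}\label{eq:pair}
\ip{Pu,u'}\equiv\int_{\RR^n}e^{2\pi ir\Phi(q)}\,b(q;\hbar)\,dq ,
\end{equation}
where $\Phi$ is real analytic and $b\sim\sum\nu^lb_l$ is compactly supported. The critical points of $\Phi$ are the points of $L\cap L'$. At such a point $e^{2\pi i\Phi}=\ip{s,s'}$, and the Hessian is the pairing $\omega\colon TL\times TL'\to\RR$.
\end{lemma}

\begin{proof}
Choose analytic Darboux coordinates in which both Lagrangians are graphs over $q$. Apply Prop.~\ref{pr:chart} and Eq.~\eqref{eq:wkb}, absorbing the scalars in the amplitudes. Then $\Phi=\varphi-\varphi'$ and $b_0=\sigma(P)|_L\,a_0\overline{a'_0}$. The remaining statements hold because $L$ and $L'$ are the graphs of $d\varphi$ and $d\varphi'$.
\end{proof}

Suppose a component of $L\cap L'$ is a clean intersection, of codimension $e$ in $L$, and $P$ is microsupported near a compact part of it. A partition of unity and stationary phase give
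\begin{equation}\label{eq:clean}
\ip{Pu,u'}\sim\ip{s,s'}^r\,r^{-e/2}\sum_lc_l\nu^l ,
\end{equation}
where $c_0$ is the integral of $\sigma(P)$ against a nowhere vanishing smooth density on the component. If the states are real, this density is locally, and hence globally, an eighth root of unity times a positive density. If $P$ is also real, every $c_l$ is a real multiple of that root.

\subsection{The handlebody vectors}

Choose $\chi\in C_c^\infty(\RR^{\Lambda_0})$, nonnegative and not identically zero on $\Delta$, whose support meets the real points of $G_\CC^2/\!/G_\CC$ only in $\Delta$. Regard it as a function on $\RR^\Lambda$ through $t$. Then $\WF(\chi(T))\subset\Omega$. Fix a plain handlebody $H_*$ and set
\[
u_H=v_H\big/\ip{\chi(T)v_{H_*},v_{H_*}}^{1/2}.
\]
By Lemma~\ref{lm:haar} the denominator is positive for large $r$, and $\|u_H\|$ is bounded.

Let $H$ be decorated and $H'$ plain. Their first $g$ summands glue along $\Sigma_0$ to give a closed manifold $M$, in which the cores of $H$ form a colored link $J$. Let $K$ be a light graph lying over the part of $\Sigma$ which comes from $\Sigma_0$.

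\begin{lemma}\label{lm:key}
There is an integer $m$, independent of $r$ and $K$, such that
\begin{equation}\label{eq:key}
\ip{\chi(T)T_Ku_H,u_{H'}}=\kappa^m\eta^{g-1}Z_r(M,J,K).
\end{equation}
Up to a negligible error, the left side is unchanged by inserting an operator in $\Psi$ which equals $1$ microlocally near the compact set $L_H\cap L_{H'}\cap\operatorname{supp}\chi$.
\end{lemma}

\begin{proof}
Gluing $H$ to $H'$ gives $M\#M_F$, where $M_F$ is the double of $H_F$. If $h$ is a polynomial in $t$, then $h(T)$ is the operator of a combination of graphs in $M_F$. So Eq.~\eqref{eq:sum} gives
\[
\ip{h(T)T_Kv_H,v_{H'}}=\kappa^mZ_r(M,J,K)\,Z_r(M_F,h)/\eta .
\]
For $H=H'=H_*$ and $K$ empty, $m=0$ and $Z_r(M)=\eta^{1-g}$. Eliminate $Z_r(M_F,h)$ between the two identities. Letting $h$ tend to $\chi$ at fixed $r$ gives Eq.~\eqref{eq:key}.

By Lemma~\ref{lm:omega} and Prop.~\ref{pr:ann}, at each point of $\Omega\setminus L_H$ some annihilator of $u_H$ is microlocally invertible. So $\WF(u_H)\cap\Omega\subset L_H$, and likewise for $H'$. This proves the second claim.
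\end{proof}

\begin{proposition}\label{pr:states}
After all charts are multiplied by one unit sequence, every $u_H$ is a classical state of order zero on $L_H\cap\Omega$ with phase $s_H$. If $H$ is plain, $u_H$ is a real state.
\end{proposition}

\begin{proof}
By Prop.~\ref{pr:ann}, Lemma~\ref{lm:wkb} applies near each point of $L_H\cap\Omega$. On overlapping neighborhoods the resulting scalars differ by a classical sequence of order zero, which is of real type if $H$ is plain. As $L_H\cap\Omega$ is connected, there is a single sequence $c_H$ such that $u_H$ is everywhere on it $c_H$ times a state of the required kind. It is bounded because $\|u_H\|$ is. It remains to determine the $c_H$.

Let $H$ be plain. Eq.~\eqref{eq:key} gives $\ip{\chi(T)u_H,u_H}=1$. So $|c_H|$ is of real type and order zero, by Eq.~\eqref{eq:clean}.

Next suppose $H$ and $H'$ are plain, and that their cut systems on $\Sigma_0$ differ by replacing one curve with another which meets it once. Then $M$ is the connected sum of $g-1$ copies of $S^1\times S^2$, and Eq.~\eqref{eq:key} gives $\ip{\chi(T)u_H,u_{H'}}=\kappa^m\eta$. The Lagrangians meet in $\Omega$ cleanly along the connected set $G^{g-1}\times\Delta$. There $\ip{s_H,s_{H'}}=1$, since $\cs$ vanishes on a connected sum of copies of $S^1\times S^2$. By Eq.~\eqref{eq:clean}, the same inner product is $c_H\overline{c_{H'}}$ times a sequence of real type. Hence $c_H/c_{H'}$ is of real type. By the theorem of Hatcher and Thurston \cite{HT80}, such moves connect any two cut systems. So multiplying all charts by $c_{H_*}/|c_{H_*}|$ proves the claim for every plain $H$.

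Finally let $H$ be arbitrary. Let $H'$ be the plain handlebody whose first $g$ meridians are the longitudes of $H$. Then $J$ is a zero-framed unlink in $S^3$, and
\[
\ip{\chi(T)u_H,u_{H'}}=\kappa^m\prod_{j\le g}\eta_{k\theta_j}.
\]
This is classical of order $-e/2$, where $e=\sum_{j\le g}\dim G_{\theta_j}$. The Lagrangians meet in $\Omega$ cleanly along $\prod_{j\le g} C_{\theta_j}\times\Delta$, which has codimension $e$. There $\ip{s_H,s_{H'}}=1$ for a suitable branch, since filling in the longitudes of the unlink gives a connected sum of copies of $S^1\times S^2$. So Eq.~\eqref{eq:clean} shows that $c_H$ times a sequence with an expansion $\sum c_l\nu^l$ is classical of order zero. As $c_H$ is bounded, $c_0\ne0$. Therefore $c_H$ is classical of order zero.
\end{proof}

\section{The large $r$ asymptotics}\label{sc:asym}

Let $M$ be a closed connected oriented three-manifold. Let $J\subset M$ be a framed oriented link, possibly empty, whose $j$th component has color $k\theta_j$ with $\theta_j\in\alc$. Let $K$ be a light graph in $M\setminus J$. Define
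\[
R=\{\rho\in\Hom(\pi_1(M\setminus J),G):\ \rho(\mu_j)\in C_{\theta_j}\text{ for all }j\}.
\]
This is a compact real algebraic set, so it has finitely many components. Let $T_\rho R$ be the space of cocycles with values in $\operatorname{Ad}\rho$ whose restriction to each meridian is a coboundary. Call a component $N$ \emph{nondegenerate} if it is a manifold with tangent spaces $T_\rho R$. This allows reducible connections, with stabilizers that vary along $N$. Put
\[
\delta(N)=\max_{\rho\in N}\dim T_\rho R-d .
\]
If $J$ is empty, $\delta(N)$ is the maximum of $\dim H^1(M;\operatorname{Ad}\rho)-\dim H^0(M;\operatorname{Ad}\rho)$. Choose a real representative $\cs(N)$ of the Chern--Simons invariant of each component.

\begin{theorem}\label{th:main}
Let $G$ be any compact, simply connected, simple Lie group. As $k\to\infty$ through the multiples of $k_0$,
\begin{equation}\label{eq:osc}
Z_r(M,J,K)\equiv r^{(g-1)d/2}\sum_i\int_{\RR^n}e^{2\pi ir\Phi_i(q)}\,b_i(q;\hbar)\,dq
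\end{equation}
for some $g$ and $n=(g+1)d$. The sum is finite, the $b_i$ are compactly supported and have expansions in powers of $\hbar$, and the $\Phi_i$ are real analytic with critical values among the Chern--Simons invariants of points of $R$. Consequently there is a positive integer $D$ such that, to all orders,
\begin{equation}\label{eq:aec}
Z_r(M,J,K)\sim\sum_{N\in\pi_0R}e^{2\pi ir\cs(N)}\sum_{\substack{a\in D^{-1}\ZZ\\ a\le\delta(N)/2}}\ \sum_{b=0}^{n-1}z_{N,a,b}\,r^a(\log r)^b .
\end{equation}
The contribution of $N$ is $O(r^{\delta(N)/2})$. If $N$ is nondegenerate, its series is $r^{\delta(N)/2}$ times a power series in $1/r$.
\end{theorem}

\begin{proof}
Take a Heegaard splitting of the exterior of $J$, of genus $g\ge2$, with all the boundary tori on one side. This makes the components of $J$ cores of distinct summands of a handlebody. Give the other cores the trivial color, and push $K$ into a collar of the splitting surface. Adding $H_F$ to both sides gives $H$ and $H'$ as in Lemma~\ref{lm:key}.

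The section over $\Delta$ identifies $L_H\cap L_{H'}\cap\Omega$ with $R\times\Delta$. It identifies the intersection of the tangent spaces with $T_\rho R\oplus T\Delta$. On this set $\ip{s_H,s_{H'}}=e^{2\pi i\cs(\rho)}$, since $\cs$ is additive under connected sum and vanishes on $M_F$. Cover $R\times(\Delta\cap\operatorname{supp}\chi)$ by finitely many small balls, each meeting only one component, and insert a partition of unity in Eq.~\eqref{eq:key}. Prop.~\ref{pr:states} and Lemma~\ref{lm:pair} give Eq.~\eqref{eq:osc}.

Now use the following consequence of resolution of singularities \cite{Mal74}, \cite[Thm.~6.3]{AGV88}. Let $\Phi$ be real analytic near $q_0\in\RR^n$, and let $b$ be smooth and supported close enough to $q_0$. Then $e^{-2\pi ir\Phi(q_0)}\int e^{2\pi ir\Phi}b\,dq$ has an asymptotic expansion in terms $r^a(\log r)^j$. Here $j<n$, and $a$ runs over finitely many decreasing arithmetic progressions of rational numbers which depend only on $\Phi$. The critical point need not be isolated. Applied to each coefficient of each $b_i$, this gives the expansion.

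At a point over $\rho$ the Hessian of $\Phi_i$ has rank $e=gd-\dim T_\rho R$. Stationary phase in $e$ of the variables, with the others as parameters, bounds the integral near that point by $O(r^{-e/2})$. Since $(g-1)d-e=\dim T_\rho R-d$, this gives the stated bound. If $N$ is nondegenerate, the intersection along $N\times\Delta$ is clean, and Eq.~\eqref{eq:clean} gives the last claim.
\end{proof}

\begin{remark}
An elementary example explains the form of Eq.~\eqref{eq:aec}. Take $G=SU(2)$. Glue three copies of $(\text{punctured torus})\times S^1$ to $(\text{pair of pants})\times S^1$, exchanging the two circles of each boundary torus. The Verlinde formula gives
\[
|Z_r|=\sqrt{r/2}\sum_{j<r,\ j\text{ odd}}\frac{(r-j)^3}{\sin(\pi j/r)}=\frac{r^{9/2}\log r}{2\sqrt2\,\pi}+O(r^{9/2}).
\]
So a statement for all manifolds has to admit logarithms.
\end{remark}

Now let $J$ be empty and $N$ nondegenerate. The Heegaard splitting gives $M$ a cell structure whose cochain complex, with coefficients in $\operatorname{Ad}\rho$, is
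\[
\Lie\xrightarrow{\partial_0}\Lie^g\xrightarrow{\partial_1}\Lie^g\xrightarrow{\partial_2}\Lie .
\]
Write $\det'$ for the product of the nonzero singular values of a map. Each of the two handlebodies embeds $N$ in $G^g$. Let $\mathrm{vol}$ and $\mathrm{vol}'$ be the two induced Riemannian densities, and define the torsion density
\[
\tau^{1/2}=\bigl(\mathrm{vol}\cdot\mathrm{vol}'/{\det}'\partial_1\bigr)^{1/2}.
\]

\begin{theorem}\label{th:lead}
If $J$ is empty and $N$ is nondegenerate, there is an integer $m_N$, independent of $K$, such that the contribution of $N$ to Eq.~\eqref{eq:aec} is
\[
e^{2\pi ir\cs(N)}\,r^{\delta(N)/2}\Bigl(\frac{e^{\pi im_N/4}}{\Vol G}\int_Nf_K\,\tau^{1/2}+O(1/r)\Bigr).
\]
In particular, suppose $H^1(M;\operatorname{Ad}\rho)=0$, and let $G_\rho$ be the centralizer of $\rho$. Then the orbit of $\rho$ is a nondegenerate component with $\delta=-\dim G_\rho$, and its leading coefficient is
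\[
e^{\pi im_N/4}\,\frac{f_K(\rho)\,\operatorname{Tor}(\rho)^{1/2}}{\Vol G_\rho},
\]
where $\operatorname{Tor}(\rho)={\det}'\partial_0\,{\det}'\partial_2/{\det}'\partial_1$ is the Reidemeister torsion.
\end{theorem}

\begin{proof}
Let $d\mu$ be the image on $\Delta$ of Haar probability measure on $G^2$. Compute $\lim\ip{Pu_H,u_H}$ once by Lemma~\ref{lm:haar} and once in a chart. This shows that the leading amplitude of $u_H$, on $L_H\cap\Omega=G^g\times\Delta$, satisfies
\[
|a_0|^2dq=\frac{d\mathrm{vol}_{G^g}\,d\mu}{(\Vol G)^g\int\chi\,d\mu}.
\]
The same holds for $H'$.

Let $\xi$ and $\xi'$ be tangent to $L_H$ and $L_{H'}$. By Poincar\'e duality for $(H',\Sigma)$, $\omega(\xi,\xi')$ is up to sign the sum, over the meridian discs of $H'$, of the value of $\xi$ on the boundary of the disc paired with the value of $\xi'$ on the dual core. The discs of $H_F$ contribute nothing, as they are also discs of $H$. So the Hessian in Lemma~\ref{lm:pair} is $\pm\ip{\partial_1\xi,\xi'}$ on the two factors $\Lie^g$. By Eq.~\eqref{eq:clean} for real states, the leading contribution of $N$ to the left side of Eq.~\eqref{eq:key} is an eighth root of unity times
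\[
e^{2\pi ir\cs(N)}\,r^{-(gd-\dim N)/2}\,(\Vol G)^{-g}\int_Nf_K\,\tau^{1/2}.
\]
The factors $\int\chi\,d\mu$ have cancelled. Multiply by $\kappa^{-m}\eta^{1-g}$ to get the first claim.

If $H^1=0$, the orbit of $\rho$ has tangent space $T_\rho R$, so it is a nondegenerate component. Its two Riemannian volumes are ${\det}'\partial_0\,\Vol G/\Vol G_\rho$ and ${\det}'\partial_2\,\Vol G/\Vol G_\rho$. Both densities are $G$-invariant, and the second claim follows.
\end{proof}

\begin{remark}
For $SU(2)$ the factor $1/\Vol G_\rho$ equals $1/2$, $2^{-1/2}$ or $2^{1/2}\pi$ according as $\rho$ is irreducible, abelian but not central, or central. These are the constants which Charles and March\'e find for fillings of the figure eight knot \cite{CM15}.
\end{remark}

\section{Conclusion}

Thm.~\ref{th:main} replaces the Chern--Simons path integral, up to a negligible error, by finite-dimensional integrals whose stationary points come from flat connections. The stationary phase expansion is then a theorem, for every compact simply connected simple group and in the presence of Wilson lines of either kind. For $M=S^3$ it gives the asymptotics of the colored quantum invariant $Z_r(S^3,J)/\eta$ of any link, for any simple Lie algebra, when the colors are proportional to the level.

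Some parts of the physical prediction are not addressed here. The argument shows that the phase in Thm.~\ref{th:lead} is an eighth root of unity, but it does not identify $m_N$ with the spectral flow expression of \cite{FG91}. It does not identify the higher coefficients with Feynman integrals, and it does not compute the leading coefficient when $J$ is nonempty. Finally, components with equal Chern--Simons invariant may cancel, so the theorem does not assert that every Chern--Simons value occurs with a nonzero coefficient.

\end{document}
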